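\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathrm d}\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Id}{\operatorname{Id}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\Dop}{\mathcal D}\newcommand{\bK}{\mathbf K}
\newcommand{\hE}{\widehat E}\newcommand{\eps}{\varepsilon}
\title[Finsler metrics of constant and scalar flag curvature]{The local classification of analytic Finsler metrics of constant and scalar flag curvature}
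\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We classify locally all real analytic Finsler metrics of constant flag curvature, in every dimension and for every value of the curvature. Projective flatness is not assumed. Such a metric is determined by its Minkowski norm and its exponential map at one point, and both can be prescribed arbitrarily. The metric is recovered by an implicit formula which extends that of Shen and Li. In dimensions at least three we classify in the same way all analytic metrics of scalar flag curvature; the only further datum is the curvature along the geodesics through the point. For smooth metrics of constant flag curvature we classify the jets of every order along a tangent fibre. Finally, every smooth strongly convex Hilbert geometry can be deformed through complete reversible metrics of flag curvature $-1$ which are not locally projectively flat.
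\end{abstract}

\maketitle

\section{Introduction}
The best understood Finsler metrics of constant flag curvature come from Hilbert's fourth problem. They are the projectively flat ones, whose geodesics are straight lines, and their study goes back to Funk~\cite{Funk} and Berwald~\cite{Berwald}. Shen~\cite{Shen} and Li~\cite{Li} described them by the restrictions $\psi$ and $\phi$ of the metric and of its projective factor to one tangent space. If the curvature is $K=-c^2\ne0$, their formula is
\begin{equation}\label{eq:ShenLi}
 F=\frac{Q_+-Q_-}{2c},\qquad Q_\pm=(\phi\pm c\psi)(y+xQ_\pm).
\end{equation}
Li and Zhao~\cite{LZ} developed the global theory. Recently Li, Liu and Zhang~\cite{LLZ} proved that one fibre determines the metric on every connected domain. They also showed that for $K>0$ a solution exists only when $\psi$ and $\phi$ are real analytic.

In Finsler geometry, however, constant curvature does not force the geodesics to be straight. To describe all metrics of constant flag curvature, and more generally of scalar flag curvature, is a basic problem of the subject; see \cite[Appendix~A]{Troyanov} and \cite{LZ}. Classifications exist in special classes. Bao, Robles and Shen~\cite{BRS} treated Randers metrics of constant curvature, and Feng~\cite{Feng} gave a normal form for Randers metrics of scalar curvature. Shen~\cite{Shen26} expanded all analytic projectively flat metrics in power series. Metrics with $K=1$ on $\mathbb S^2$ are related to Zoll metrics and Weyl structures \cite{Bryant,LM}. The most general local result is due to Bryant~\cite{Bryant}: in dimension $n\ge3$ the solutions of $K=1$ depend on $n(n-1)$ functions of $n$ variables. That count concerns generalized Finsler structures, which need only be defined near one tangent direction. It does not say which of them are Finsler metrics.

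In this paper we solve the local problem for real analytic Finsler metrics, defined and strongly convex in all directions. The data again live at one point. The projective factor is replaced by the exponential map.

Throughout, $n\ge2$. A function $f(t,y)$, defined for $y\in\R^n\setminus\{0\}$ and $|t||y|$ small, is \emph{polar} if $f(t,\lambda y)=f(\lambda t,y)$ for $\lambda>0$. This is the same as an arbitrary function near $\{0\}\times\Sn$ in $\R\times\Sn$. A \emph{fan} is a real analytic polar map
\begin{equation}\label{eq:fan}
 E(t,y)=ty+t^2E_2(y)+t^3E_3(y)+\cdots\in\R^n .
\end{equation}
Thus a fan is any analytic family of curves through the origin, one in each direction, and $E_m$ is positively $m$-homogeneous. For a Finsler metric $F$ near $0\in\R^n$, let $t\mapsto E_F(t,y)$ be the geodesic from $0$ with initial velocity $y$. If $F$ is analytic on the slit bundle, then $E_F$ is a fan.

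To a fan $E$ we attach a Riemann--Hilbert problem. Given $y\ne0$ and a small $x$, we seek a holomorphic map $\sigma\mapsto w(x,y,\sigma)$ on a large disc, close to the constant $y$, such that on an annulus
\begin{equation}\label{eq:RH}
 E\bigl(t,w(x,y,1/t)\bigr)=x+ty+(\text{terms in }t^2,t^3,\ldots).
\end{equation}
It is solved by a contraction in Lemma~\ref{lem:RH}. For $E=ty$ the solution is $w=y+\sigma x$, the expression which occurs in \eqref{eq:ShenLi}. Given $K\in\R$ and a Minkowski norm $\psi$, put
\begin{equation}\label{eq:hatE}
 A_K(z)=\int_0^z\frac{\dd s}{1+Ks^2},\qquad
 \hE(t,y)=E\Bigl(\frac{A_K(t\psi(y))}{\psi(y)},\,y\Bigr).
\end{equation}

\begin{main}\label{thmA}
Let $K\in\R$, let $\psi$ be any real analytic Minkowski norm on $\R^n$, and let $E$ be any fan. There is exactly one germ at the origin of a real analytic Finsler metric $F$ of constant flag curvature $K$ with
\[
 F(0,\cdot)=\psi,\qquad E_F=E .
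\]
Let $w$ solve \eqref{eq:RH} for the fan $\hE$. Then $F=\psi(w(x,y,0))$ if $K=0$, and
\begin{equation}\label{eq:formula}
 F=\frac{Q_+-Q_-}{2c},\qquad Q_\pm=\pm c\,\psi\bigl(w(x,y,Q_\pm)\bigr)
\end{equation}
if $K=-c^2\ne0$. The pointed germs with data $(\psi,E)$ and $(\tilde\psi,\tilde E)$ are isometric if and only if there is an analytic diffeomorphism germ $f$ of $(\R^n,0)$ with $\tilde\psi\circ\dd f_0=\psi$ and $f(E(t,y))=\tilde E(t,\dd f_0y)$.
\end{main}

Every analytic metric has such data, so the list is complete. For a Riemannian metric the exponential map is a chart, in which $E=ty$, and one recovers the local uniqueness of space forms. A Finslerian exponential map is in general not smooth at the origin. Theorem~\ref{thmA} says that its singularity is, together with $\psi$, a complete invariant, and that constant curvature imposes no condition on it.

A metric has \emph{scalar flag curvature} if its flag curvature is a function $\bK(x,y)$ of the flagpole alone. This class contains all projectively flat metrics, and in dimension two it contains all metrics. For such a metric let $\kappa_F=\bK(E_F,\partial_tE_F)$, a polar function.

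\begin{main}\label{thmB}
Let $n\ge3$. Let $\psi$ be any real analytic Minkowski norm, $E$ any fan, and $\kappa$ any real analytic polar function. There is exactly one germ at the origin of a real analytic Finsler metric $F$ of scalar flag curvature with
\[
 F(0,\cdot)=\psi,\qquad E_F=E,\qquad \kappa_F=\kappa .
\]
It is given by the contour integral \eqref{eq:contour}. Two such pointed germs are isometric if and only if their data correspond under an analytic diffeomorphism germ.
\end{main}

We next turn to smooth metrics. Here $E_m$ denotes the $m$-th Taylor coefficient of $E_F$ in $t$. By the \emph{$k$-jet of $F$ along the initial fibre} we mean its Taylor polynomial of degree $k$ in $x$ at $x=0$, whose coefficients are functions of $y\ne0$.

\begin{main}\label{thmC}
Fix $K\in\R$ and $k\ge1$. The $k$-jets along the initial fibre of smooth Finsler metrics of constant flag curvature $K$ correspond bijectively to the lists $(\psi,E_2,\ldots,E_{k+1})$, where $\psi$ is any smooth Minkowski norm and $E_m:\R^n\setminus\{0\}\to\R^n$ is any smooth positively $m$-homogeneous map.
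\end{main}

In particular, every smooth Minkowski norm is a tangent norm of a metric with $K=1$. Hence the analyticity found in \cite{LLZ} is an effect of projective flatness. We stress that in the smooth category we classify jets and not germs.

Our last result is global. By a theorem going back to Funk and Berwald, a complete reversible projectively flat metric with $K=-1$ on a convex domain is a Hilbert metric; see \cite{Troyanov,LZ}. We show that projective flatness cannot be omitted, in any dimension, even for metrics uniformly close to hyperbolic space.

\begin{main}\label{thmD}
Let $\Omega\ni0$ be a bounded convex domain with smooth strongly convex boundary, let $F_\Omega$ be its Hilbert metric, and let $E$ be any fan. There is $C>0$ such that, for all small $\eps>0$, the domain $\Omega$ carries a smooth, forward and backward complete Finsler metric $F_\eps$ of flag curvature $-1$ with the following properties.
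\begin{enumerate}
\item[(i)] $(1-C\eps)F_\Omega\le F_\eps\le(1+C\eps)F_\Omega$.
\item[(ii)] Up to parametrization, its geodesics through $0$ are arcs of the curves $t\mapsto\eps^{-1}E(\eps t,y)$.
\item[(iii)] It is reversible if $E(-t,-y)=E(t,y)$.
\item[(iv)] It is not projectively flat in any chart at $0$, unless $y\wedge E_2(y)$ is a polynomial.
\end{enumerate}
\end{main}

For example, the fan
\begin{equation}\label{eq:example}
 E(t,y)=ty+t^2\,\frac{(y^1)^4}{|y|^2}\,e_2
\end{equation}
gives complete reversible metrics with $K=-1$ that are not locally projectively flat. We know of no earlier example of this kind.

The method comes from twistor theory. Problem \eqref{eq:RH} is a form of Penrose's nonlinear graviton construction~\cite{Penrose}. The use of Liouville's theorem to extract differential equations from such a problem is standard; see for instance \cite{MS}. Grossman~\cite{Grossman} developed the twistor theory of path geometries, and Casey, Dunajski and Tod~\cite{CDT} discussed its relation to scalar flag curvature in dimension three, an observation which they credit to Mettler. The boundary condition used for Theorem~\ref{thmC} follows the idea of LeBrun and Mason~\cite{LeM}. The new point is that the exponential map at one point can serve as the twistor transition function. This choice treats all tangent directions at once. It also fixes the usual freedom in the transition function, so that the data become invariants of the metric.

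Section~\ref{sec:prelim} collects the facts on sprays that we need. Section~\ref{sec:exist} solves \eqref{eq:RH} and constructs the analytic metrics. Section~\ref{sec:unique} proves uniqueness and completes the proofs of Theorems~\ref{thmA} and~\ref{thmB}. Theorems~\ref{thmC} and~\ref{thmD} are proved in Sections~\ref{sec:smooth} and~\ref{sec:complete}.

\section{Preliminaries}\label{sec:prelim}

We use the summation convention. Homogeneity always means positive homogeneity, and functions of $y$ are considered only for $y\ne0$. For a vector-valued map, the subscripts $x$ and $y$ denote Jacobian matrices. We put $\Dop=y^j\partial_{x^j}$.

A \emph{spray} is given by smooth functions $G^i(x,y)$, two-homogeneous in $y$. Its geodesics solve $\ddot x+2G(x,\dot x)=0$. Set
\[
 \delta_k=\partial_{x^k}-G^j_{y^k}\partial_{y^j},\qquad
 X=y^k\delta_k=\Dop-2G^j\partial_{y^j}.
\]
The field $X$ generates the geodesic flow $\varphi_t$. The Riemann curvature is
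\begin{equation}\label{eq:R}
 R^i{}_j=2G^i_{x^j}-\Dop G^i_{y^j}+2G^kG^i_{y^ky^j}-G^i_{y^k}G^k_{y^j},
\end{equation}
and the spray is \emph{R-flat} if it vanishes. We use the following standard facts; see \cite{ShenBook}.
\begin{enumerate}
\item[(F1)] If the fields $\delta_k$ commute, the spray is R-flat.
\item[(F2)] A spray is the geodesic spray of a Finsler metric $F$ if and only if $\delta_kF=0$ for all $k$.
\item[(F3)] If $P$ is one-homogeneous, the spray $G^i+Py^i$ has the same oriented geodesics as $G^i$, up to parametrization. Its curvature is $R^i{}_j+(P^2-XP)\delta^i_j+\tau_jy^i$ for some functions $\tau_j$.
\item[(F4)] A Finsler metric has scalar flag curvature $\bK$ if and only if $R^i{}_j=\bK F^2\delta^i_j+\tau_jy^i$ for some $\tau_j$. In that case $\tau_j=-\bK FF_{y^j}$.
\end{enumerate}

All our metrics are projective changes of R-flat sprays. The next lemma is the usual calculus of such changes. Solutions of \eqref{eq:Funk} are the Funk functions of \cite{ShenBook}, and for $G=0$ this is the scalar equation studied in \cite{LLZ}.

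\begin{lemma}\label{lem:change}
Let $G$ be an R-flat spray.
\begin{enumerate}
\item[(i)] Let $F$ be a Finsler metric and $P$ a one-homogeneous function with $\delta_kF=(PF)_{y^k}$. Then the spray of $F$ is $G+Py$, and $F$ has scalar flag curvature $(P^2-XP)/F^2$.
\item[(ii)] Let $K=-c^2\ne0$, and let $Q_\pm$ be one-homogeneous, possibly complex, solutions of
\begin{equation}\label{eq:Funk}
 \delta_kQ=QQ_{y^k}.
\end{equation}
Suppose that $P=(Q_++Q_-)/2$ is real and that $F=(Q_+-Q_-)/(2c)$ is a Finsler metric. Then $F$ has spray $G+Py$ and constant flag curvature $K$. If $Q_\pm(0,y)=\pm c\psi(y)$, then $F(\varphi_t(0,y))=\partial_tA_K(t\psi(y))$, where $\varphi_t$ is the flow of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The horizontal fields of $G+Py$ are $\delta_k-P_{y^k}y^j\partial_{y^j}-P\partial_{y^k}$. They annihilate $F$ by hypothesis. Now apply (F2)--(F4).

(ii) Since $PF=(Q_+^2-Q_-^2)/(4c)$, equation \eqref{eq:Funk} gives $\delta_kF=(PF)_{y^k}$. Contracting \eqref{eq:Funk} with $y^k$ gives $XQ_\pm=Q_\pm^2$. As $Q_\pm=P\pm cF$, we obtain $XP=P^2+c^2F^2$, and the curvature in (i) is $-c^2$. Finally, $XQ=Q^2$ integrates to $Q\circ\varphi_t=Q/(1-tQ)$. With the given initial values this yields $F(\varphi_t(0,y))=\psi/(1+Kt^2\psi^2)$.
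\end{proof}

The sprays and the functions $Q_\pm$ will both come from the linear system
\begin{equation}\label{eq:Lax}
 \delta_k\Phi=\sigma\,\Phi_{y^k},\qquad k=1,\ldots,n,
\end{equation}
in which $\sigma=1/t$ is a real or complex parameter. For complex $\sigma$, solutions are required to be holomorphic in $\sigma$. Any holomorphic function of $\sigma$ and of solutions is again a solution. So is any smooth function of them, when they are real.

\begin{lemma}\label{lem:Lax}
Let $G$ be a spray.
\begin{enumerate}
\item[(i)] If \eqref{eq:Lax} with $\sigma=0$ has an $\R^n$-valued solution $\eta$ with $\eta_y$ invertible, then $G$ is R-flat.
\item[(ii)] Let $\gamma(x,y,t)$ be smooth, with $\gamma(x,y,0)=x$, $\gamma(x,\lambda y,t)=\gamma(x,y,\lambda t)$ and $t\delta_k\gamma=\gamma_{y^k}$. Then, for small $t$, the curve $\gamma(x,y,\cdot)$ is the geodesic with initial vector $(x,y)$.
\item[(iii)] If $\sigma=Q(x,y)$ is a simple zero of a scalar solution $\Phi$ of \eqref{eq:Lax}, then $Q$ solves \eqref{eq:Funk}.
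\end{enumerate}
\end{lemma}

\begin{proof}
(i) The field $[\delta_j,\delta_k]$ is vertical and annihilates $\eta$. Hence it is zero, and (F1) applies.

(ii) Contraction with $y^k$ gives $tX\gamma=y^k\gamma_{y^k}=t\gamma_t$. Thus $\gamma(\varphi_s(x,y),t-s)$ is independent of $s$. Compare $s=0$ and $s=t$.

(iii) Apply $\delta_k-Q\partial_{y^k}$ to $\Phi(x,y,Q(x,y))=0$. By \eqref{eq:Lax}, what remains is $\Phi_\sigma\,(\delta_kQ-QQ_{y^k})=0$.
\end{proof}

\section{The Riemann--Hilbert problem and existence}\label{sec:exist}

We first show that every fan consists of the geodesics through the origin of an R-flat spray. The metrics are then found in the projective class of that spray.

\subsection{From a fan to an R-flat spray}

\begin{lemma}\label{lem:RH}
Let $E$ be a fan and let $\rho>0$ be sufficiently small. For $x$ in a ball about $0$ and all $y\ne0$ there are analytic maps
\[
 w(x,y,\sigma)\quad(|\sigma|<|y|/\rho),\qquad
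 \gamma(x,y,t)=x+ty-t^2G(x,y)+O(t^3)\quad(|t|<3\rho/|y|),
\]
holomorphic in $\sigma$ and $t$ and real for real arguments, with the following properties.
\begin{enumerate}
\item[(i)] $\gamma(x,y,t)=E(t,w(x,y,1/t))$ for $\rho<|t||y|<3\rho$.
\item[(ii)] $|w-y|\le C_\rho|x||y|$. In particular $w(0,y,\sigma)=y$ and $\gamma(0,y,t)=E(t,y)$.
\item[(iii)] $w(x,\lambda y,\lambda\sigma)=\lambda w(x,y,\sigma)$ and $\gamma(x,\lambda y,t)=\gamma(x,y,\lambda t)$ for $\lambda>0$.
\item[(iv)] $G$ is an analytic R-flat spray with geodesics $\gamma$, and
\[
 \delta_kw=\sigma w_{y^k},\qquad t\delta_k\gamma=\gamma_{y^k}.
\]
\item[(v)] If $E(-t,-y)=E(t,y)$, then $\gamma(x,-y,-t)=\gamma(x,y,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the contraction.} Write $E(t,w)=tw+t^2V(t,w)$. By compactness of $\Sn$ there are $r,b>0$ such that $V$ extends to a bounded holomorphic map for $|t|<r$ and for $w\in\C^n$ within distance $4b$ of $\Sn$. In this step distances are taken in the maximum norm. Let $\rho\le r/4$. Let $\mathcal A$ be the Banach algebra of Laurent series $\sum a_jt^j$ with norm $\sum|a_j|\rho^j$, and let $\Pi$ be the projection onto the subalgebra $\mathcal A_-$ of series with $a_j=0$ for $j>0$.

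Let $y\in\C^n$ be within distance $b$ of $\Sn$, and let $v\in\mathcal A_-^n$ satisfy $\|v\|<2b$. Substitution into the Taylor series of $V$ at $(0,y)$ defines $V(t,y+v)\in\mathcal A^n$. It is holomorphic in $(y,v)$ and bounded independently of $\rho$. By Cauchy's estimate it has a Lipschitz constant $C_1$ on $\|v\|\le b$ that does not depend on $\rho$. Consider the equation
\begin{equation}\label{eq:fixed}
 v=\frac xt-\Pi\bigl(tV(t,y+v)\bigr).
\end{equation}
We have $\|t\|=\rho$ and $\Pi(tV(t,y))=0$. Hence, if $C_1\rho\le\frac12$ and $|x|\le b\rho/2$, the right side is a contraction of the ball $\|v\|\le b$. Its fixed point satisfies $\|v\|\le2|x|/\rho$. It is holomorphic in $(x,y)$, being the uniform limit of the iterates, and it has real coefficients for real $(x,y)$.

Put $w=y+v$, regarded as a function of $\sigma=1/t$, and $\gamma=E(t,w)$. The map $\gamma$ is holomorphic for $\rho<|t|<4\rho$ and continuous up to $|t|=\rho$. By \eqref{eq:fixed} its Laurent series is
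\[
 x+ty+t\,(1-\Pi)\bigl(tV(t,w)\bigr)=x+ty+O(t^2).
\]
So $\gamma$ extends to the disc $|t|<4\rho$. We define $-G$ to be its coefficient of $t^2$. Under the hypothesis of (v), the series $-v(-t)$ solves \eqref{eq:fixed} for $(x,-y)$, and (v) follows from uniqueness of the fixed point.

\emph{Step 2: Liouville's theorem.} The matrix $B=\gamma_y/t=\Id-tG_y+O(t^2)$ is holomorphic in the disc. At $x=0$ we have $B=\Id+tV_w(t,y)$ and $w_y=\Id$. Take $\rho$ small, then $x$ small and $y$ near $\Sn$. Then $B$ is invertible for $|t|\le3\rho$ and $w_y$ is invertible for $|\sigma|\le1/\rho$. On the annulus,
\[
 \gamma_x=E_ww_x,\qquad B=\sigma E_ww_y,\qquad\text{so}\qquad
 B^{-1}\gamma_x=t\,w_y^{-1}w_x .
\]
The left side of the last equation is holomorphic for $|t|<3\rho$. The right side is holomorphic for $|t|>\rho$ and is $O(t)$ at infinity. Both therefore equal a polynomial of degree at most one. Since $\gamma_x=\Id+O(t^2)$, this polynomial is $\Id+tG_y$. Thus
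\begin{equation}\label{eq:matrixLax}
 w_x=w_y(\sigma\Id+G_y),\qquad t\gamma_x=\gamma_y(\Id+tG_y),
\end{equation}
which are the two equations in (iv).

Since $E$ is polar, $tE_t=E_ww$, and this identity persists for complex arguments. On the annulus it gives $t\gamma_t=E_w(w-\sigma w_\sigma)$. Hence
\[
 B^{-1}\,\frac{\gamma_yy-t\gamma_t}{t}=w_y^{-1}\bigl(w_yy+\sigma w_\sigma-w\bigr).
\]
The two sides define a bounded entire function of $t$, which vanishes at $t=0$. Both sides are therefore zero. These are the Euler identities for (iii). They show that $w$, $\gamma$ and $G$ agree, near $|y|=1$, with the homogeneous extensions of their restrictions to $|y|=1$. We use these extensions for all $y\ne0$. Then (i)--(iii) and \eqref{eq:matrixLax} hold everywhere, and $G$ is a spray. The rest of (iv) follows from Lemma~\ref{lem:Lax}, with $\eta=w(x,y,0)$.
\end{proof}

\subsection{Constant flag curvature}

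\begin{proposition}\label{prop:constant}
For any data $K,\psi,E$ as in Theorem~\ref{thmA}, the formulas stated there define an analytic Finsler metric near $0$ of flag curvature $K$, with $F(0,\cdot)=\psi$ and $E_F=E$.
\end{proposition}

\begin{proof}
The map $\hE$ of \eqref{eq:hatE} is a fan. Apply Lemma~\ref{lem:RH} to it, with $\rho$ so small that $\sqrt{|K|}\,\psi(y)<|y|/\rho$. For small $x$, the values of $w$ lie in the domain of the holomorphic extension of $\psi$, and $\psi(w)$ solves \eqref{eq:Lax}.

Let $K=0$, so that $\hE=E$. The function $F=\psi(w(x,y,0))$ equals $\psi$ at $x=0$. By compactness of $\Sn$ it is a Finsler metric for small $x$. Since $\delta_kF=0$, its spray is $G$. Thus its curvature is zero and $E_F=E$.

Let $K=-c^2\ne0$. At $x=0$, the function $\sigma\mp c\psi(w)$ has the simple zero $\pm c\psi(y)$. The implicit function theorem continues these zeros to analytic one-homogeneous functions $Q_\pm$ for small $x$. They are real if $K<0$ and complex conjugate if $K>0$. By Lemma~\ref{lem:Lax}(iii) they solve \eqref{eq:Funk}. The function $F$ in \eqref{eq:formula} is real and equals $\psi$ at $x=0$, so it is a Finsler metric near $0$. By Lemma~\ref{lem:change}(ii) it has curvature $K$, and the curve $\hE(t,y)$ is a geodesic with arclength $A_K(t\psi(y))$. Its parameter of constant speed $\psi(y)$ is therefore $s=A_K(t\psi(y))/\psi(y)$. In this parameter the curve is $E(s,y)$, by \eqref{eq:hatE}.
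\end{proof}

\subsection{Scalar flag curvature}

Let $\psi,E,\kappa$ be as in Theorem~\ref{thmB}. For each $y$ let $u_0,u_1$ be the solutions of
\[
 u_{ss}+\kappa(s,y)\psi(y)^2u=0
\]
with $(u,u_s)=(1,0)$ and $(0,1)$ at $s=0$. The quotient $T(s,y)=u_1/u_0=s+O(s^3)$ has Schwarzian derivative $\{T,s\}=2\kappa\psi^2$. Let $s=S(t,y)$ be the inverse of $t=T(s,y)$. It satisfies $\lambda S(t,\lambda y)=S(\lambda t,y)$. Hence
\[
 \hE(t,y)=E(S(t,y),y),\qquad \ell(t,y)=\psi(y)S(t,y)
\]
are a fan and an analytic polar function. For constant $\kappa$ this agrees with \eqref{eq:hatE}. Apply Lemma~\ref{lem:RH} to $\hE$. Take $\rho$, and then $x$, so small that $\ell(t,w(x,y,1/t))$ is defined on the annulus. Put
\begin{equation}\label{eq:contour}
 F(x,y)=\frac1{2\pi i}\oint_{|t||y|=2\rho}\ell\bigl(t,w(x,y,1/t)\bigr)\,\frac{\dd t}{t^2}.
\end{equation}

\begin{proposition}\label{prop:scalar}
Formula \eqref{eq:contour} defines an analytic Finsler metric near $0$ of scalar flag curvature, with $F(0,\cdot)=\psi$, $E_F=E$ and $\kappa_F=\kappa$.
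\end{proposition}

\begin{proof}
Expand $\ell(t,w(x,y,1/t))=\sum_{j\in\mathbb Z}L_j(x,y)t^j$, so that $F=L_1$. The coefficient $L_j$ is real, analytic and $j$-homogeneous. The sum solves \eqref{eq:Lax}, and comparison of coefficients gives
\begin{equation}\label{eq:recursion}
 \delta_kL_j=(L_{j+1})_{y^k},\qquad XL_j=(j+1)L_{j+1}.
\end{equation}
At $x=0$ the $L_j$ are the Taylor coefficients of $\ell(t,y)$. In particular $F(0,\cdot)=\psi$, and $F$ is a Finsler metric near $0$. With $P=L_2/F$ we have $\delta_kF=(PF)_{y^k}$. By Lemma~\ref{lem:change}(i), $F$ has the geodesics of $G$ and has scalar flag curvature $\bK=(P^2-XP)/F^2$.

By \eqref{eq:recursion}, $X^mF=(m+1)!\,L_{m+1}$. Thus the analytic functions $F(\varphi_t(0,y))$ and $\ell_t(t,y)$ have the same Taylor series in $t$. So $\ell$ is the arclength along $\hE(t,y)$. The parameter of constant speed $\psi(y)$ is $s=S(t,y)$, and $E_F=E$. Along the same curve $P=XF/(2F)=\ell_{tt}/(2\ell_t)$, whence
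\[
 \bK=\frac{P^2-P_t}{\ell_t^2}=-\frac{\{\ell,t\}}{2\ell_t^2}
 =\frac{\{t,\ell\}}2=\frac{\{T,s\}}{2\psi^2}=\kappa(s,y).\qedhere
\]
\end{proof}

\begin{remark}
For the straight fan $ty$ one has $G=0$ and $w=y+\sigma x$. The zeros of $\sigma-(\phi\pm c\psi)(w)$ then give \eqref{eq:ShenLi}, and expansion of \eqref{eq:contour} in $x$ gives the series of \cite{Shen26}.
\end{remark}

\section{One-point uniqueness}\label{sec:unique}

The uniqueness proof is independent of the construction and applies to smooth metrics. It rests on the following lemma. The case $m=1$ is contained in \cite[Lemma~3.1]{Shen26}.

\begin{lemma}\label{lem:diagonal}
Let $f(x,y)$ be a homogeneous polynomial of degree $p\ge0$ in $x$, with coefficients smooth in $y\ne0$. Suppose that for some $m>0$
\[
 \Dop f_{y^j}=mf_{x^j}\quad(1\le j\le n),\qquad f(y,y)=0\quad(y\ne0).
\]
Then $f=0$.
\end{lemma}

\begin{proof}
We argue by induction on $p$, the case $p=0$ being trivial. For $p\ge1$ the function $g=\Dop f$ has degree $p-1$, and
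\[
 g_{y^j}=f_{x^j}+\Dop f_{y^j}=(m+1)f_{x^j}.
\]
Applying $\Dop$ gives $\Dop g_{y^j}=(m+1)g_{x^j}$. Euler's identity in $x$ gives $g(y,y)=pf(y,y)=0$. By induction $g=0$. The display then shows that $f_x=0$, so $f=0$.
\end{proof}

We write $f=O_p$ if all $x$-derivatives of $f$ of order less than $p$ vanish at $x=0$, for every $y\ne0$. This property is preserved by differentiation in $y$. We write $[f]_p$ for the Taylor term of degree $p$ in $x$.

\begin{proposition}\label{prop:unique}
Let $F$ and $\tilde F$ be smooth Finsler metrics near $0$ with the same $\psi,E_2,\ldots,E_{k+1}$. Assume one of the following:
\begin{enumerate}
\item[(a)] both have the same constant flag curvature;
\item[(b)] $n\ge3$, both have scalar flag curvature, and $\kappa_F=\kappa_{\tilde F}$.
\end{enumerate}
Then $F-\tilde F=O_{k+1}$.
\end{proposition}

\begin{proof}
Let $G$ and $\tilde G$ be the sprays of the two metrics. By (F2),
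\[
 (F-\tilde F)_{x^j}=(G-\tilde G)^i_{y^j}F_{y^i}+\tilde G^i_{y^j}(F-\tilde F)_{y^i}.
\]
Starting from $F-\tilde F=O_1$ and using this identity repeatedly, we see that
\begin{equation}\label{eq:GtoF}
 G-\tilde G=O_p\quad\Longrightarrow\quad F-\tilde F=O_{p+1}.
\end{equation}
It thus suffices to prove that $G-\tilde G=O_k$. Suppose that $G-\tilde G=O_p$ with $0\le p<k$, and put $D=[G-\tilde G]_p$. We show that $D=0$.

The geodesics from the origin satisfy $E_F-E_{\tilde F}=O(t^{k+2})$. Subtraction of their differential equations gives $(G-\tilde G)(E_F,\partial_tE_F)=O(t^k)$. The left side is $t^pD(y,y)+O(t^{p+1})$. Hence
\begin{equation}\label{eq:Ddiag}
 D(y,y)=0 .
\end{equation}
This settles the case $p=0$, so let $p\ge1$.

By \eqref{eq:R}, $R^i{}_j-\tilde R^i{}_j=Z^i_j+O_p$, where
\begin{equation}\label{eq:Z}
 Z^i_j=2D^i_{x^j}-\Dop D^i_{y^j}.
\end{equation}
Since $R^i{}_i=(n-1)\bK F^2$, it follows from \eqref{eq:GtoF} that $\bK-\tilde\bK=O_{p-1}$. Put $\nu=[\bK-\tilde\bK]_{p-1}$. By (F4),
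\begin{equation}\label{eq:Z2}
 Z^i_j=a\,\delta^i_j-\tau_jy^i,\qquad a=\nu\psi^2,\qquad\tau_j=\nu\psi\psi_{y^j}.
\end{equation}

We claim that $\nu=0$. This is clear in case (a). In case (b), evaluation of $\bK-\tilde\bK$ along the geodesics from the origin gives $\nu(y,y)=0$, as above. We now derive the Bianchi identity for $Z$. From \eqref{eq:Z},
\begin{align*}
 (Z^i_j)_{y^l}-(Z^i_l)_{y^j}&=3\bigl(D^i_{x^jy^l}-D^i_{x^ly^j}\bigr),\\
 (Z^i_j)_{x^l}-(Z^i_l)_{x^j}&=\Dop\bigl(D^i_{x^jy^l}-D^i_{x^ly^j}\bigr).
\end{align*}
Thus $\Lambda_lZ^i_j=\Lambda_jZ^i_l$ for the operators $\Lambda_l=\Dop\partial_{y^l}-3\partial_{x^l}$. Inserting \eqref{eq:Z2}, we find
\[
 \beta_l\delta^i_j-\beta_j\delta^i_l=(\Lambda_l\tau_j-\Lambda_j\tau_l)\,y^i,
 \qquad \beta_l=\Lambda_la+\Dop\tau_l .
\]
In other words, $\beta(v)u-\beta(u)v\in\R y$ for all vectors $u,v$. Since $n\ge3$, for each $v$ we may choose $u$ outside the span of $v$ and $y$. Hence $\beta=0$. For $\mu=\nu\psi^3$ one has
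\[
 \Dop\mu_{y^l}-3\mu_{x^l}=\psi\beta_l=0,\qquad\mu(y,y)=0 .
\]
Lemma~\ref{lem:diagonal} with $m=3$ gives $\mu=0$, which proves the claim.

Therefore $Z=0$. By \eqref{eq:Ddiag} and \eqref{eq:Z}, Lemma~\ref{lem:diagonal} with $m=2$ applies to each component $D^i$, and $D=0$.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thmA} and~\ref{thmB}]
Existence and the formulas are Propositions~\ref{prop:constant} and~\ref{prop:scalar}. By Proposition~\ref{prop:unique}, two solutions with the same data agree to infinite order along $x=0$. If they are analytic, they agree over a ball.

An isometry carries the data of one metric to those of the other. It is analytic: near $0$ it equals $\exp_{f(p)}\circ\,\dd f_p\circ\exp_p^{-1}$ for a nearby point $p\ne0$, and exponential maps are analytic local diffeomorphisms at small nonzero vectors. Conversely, if an analytic diffeomorphism $f$ matches the data, then $f^*\tilde F$ has the data of $F$. By uniqueness it equals $F$.
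\end{proof}

\begin{corollary}\label{cor:consequences}
Let $F$ be a real analytic Finsler metric on a connected manifold.
\begin{enumerate}
\item[(i)] Let $n\ge3$ and let $F$ have scalar flag curvature. If $\bK$ equals a constant $K$ along all geodesics from one point, then $\bK\equiv K$.
\item[(ii)] Let $F$ have constant flag curvature. Then $F$ is reversible if and only if its data at one point satisfy $\psi(-y)=\psi(y)$ and $E(-t,-y)=E(t,y)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By analytic continuation it suffices to argue near the point. In (i), the metric given by Theorem~\ref{thmA} has the same data $(\psi,E,\kappa)$ as $F$, so it equals $F$ by Theorem~\ref{thmB}. For (ii), the metric $F(x,-y)$ has the same curvature as $F$, and its data are $\psi(-y)$ and $E(-t,-y)$.
\end{proof}

\begin{remark}\label{rem:notflat}
A change of coordinates with identity differential at $0$ alters $G(0,y)$ by a quadratic polynomial. Hence, if a spray has straight geodesics in some chart at $0$, then $y\wedge G(0,y)$ is a polynomial in every chart. For a Finsler metric $G(0,y)=-E_2(y)$. For the fan \eqref{eq:example}, one component of $y\wedge E_2$ is $(y^1)^5/|y|^2$, which is not a polynomial. With $\psi=|y|$ this fan therefore gives, for every $K$ and $n$, a reversible metric of curvature $K$ that is not locally projectively flat.
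\end{remark}

\begin{remark}
Uniqueness in Theorem~\ref{thmB} fails for $n=2$. The metric $|y|+(x^1y^2-x^2y^1)^6/|y|^5$ agrees with $|y|$ to fifth order wherever $x$ is parallel to $y$. It thus has the same data $(\psi,E,\kappa)$ as the Euclidean metric.
\end{remark}

\section{Smooth initial data}\label{sec:smooth}

Smooth data cannot be evaluated at complex points, so \eqref{eq:RH} has no meaning for them. We replace the annulus by a real interval across which $w$ has a jump. For $K>0$ the zeros $Q_\pm$ are not real. We deal with this by using an analytic function $\psi_0$ close to $\psi$ and absorbing the difference into $w$.

\begin{proof}[Proof of Theorem~\ref{thmC}]
The $k$-jet of $F$ determines the $(k-1)$-jet of its spray, and hence $E_2,\ldots,E_{k+1}$. The resulting map from jets to lists is injective by Proposition~\ref{prop:unique}. It remains to realize a given list. Put $N=k+1$ and $E=ty+\sum_{m=2}^Nt^mE_m$. Define $\hE$ by \eqref{eq:hatE}, and let $\hE_m$ be its Taylor coefficients.

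\emph{Step 1: scaling.} Replacing $F(x,y)$ by $F(\lambda x,y)$ preserves $\psi$. It multiplies $K$ by $\lambda^2$, and $E_m$ and $\hE_m$ by $\lambda^{m-1}$. We may therefore assume that $\sqrt{|K|}$ and the $C^2(\Sn)$ norms of $\hE_2,\ldots,\hE_N$ are at most $\eps$, where $\eps>0$ is as small as we wish. By polynomial approximation on $\Sn$, choose a positive analytic one-homogeneous function $\psi_0$ such that $\theta=\psi/\psi_0$ satisfies $\|\theta-1\|_{C^2(\Sn)}\le\eps$. The implied constants below depend only on $\psi$ and $N$.

\emph{Step 2: the solution at $x=0$.} Define $j$-homogeneous maps $b_j(y)$ by
\[
 \frac{t^2}{1+Kt^2\psi^2}\Bigl((1-\theta)y+\sum_{m=2}^Nt^{m-1}\hE_m\Bigr)
 =\sum_{j=1}^Nb_jt^{j+1}+O(t^{N+2}).
\]
They are $O(\eps)$ in $C^2(\Sn)$. Choose real functions $\chi_1,\ldots,\chi_N\in C_c^\infty((1,2))$ with $\int s^i\chi_j(s)\,\dd s=\delta^i_j$ for $0\le i\le N$. Then, as $\zeta\to\infty$,
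\[
 C_j(\zeta)=\int\frac{\chi_j(s)}{\zeta-s}\,\dd s=\zeta^{-j-1}+O(\zeta^{-N-2}).
\]
Put
\[
 w_0(y,\sigma)=\theta(y)y+\bigl(\sigma^2+K\psi(y)^2\bigr)
 \sum_{j=1}^N\frac{b_j(y)}{|y|^{j+1}}\,C_j\Bigl(\frac\sigma{|y|}\Bigr).
\]
This map is one-homogeneous in $(y,\sigma)$. It is holomorphic in $\sigma$ off the interval $[|y|,2|y|]$, including at infinity. Its boundary values $w_0^\pm$ from the two half-planes are smooth and complex conjugate. For $|y|=1$, the difference $w_0-y$ and its derivatives up to order two are $O(\eps)$, uniformly in $\sigma$. By construction, with $c^2=-K$,
\begin{equation}\label{eq:w0}
 t\,w_0(y,1/t)=\hE(t,y)+O(t^{N+1}),\qquad w_0\bigl(y,\pm c\psi(y)\bigr)=\theta(y)y .
\end{equation}

For real $\sigma$, the map $y\mapsto\re w_0^+(y,\sigma)$ differs from the identity by an $O(\eps)$-Lipschitz map vanishing at $0$. It is thus a diffeomorphism of $\R^n\setminus\{0\}$, and we may define $f$ by
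\[
 \im w_0^+(y,\sigma)=f\bigl(\re w_0^+(y,\sigma),\sigma\bigr).
\]
The map $f(W,\sigma)$ is smooth and one-homogeneous. For $0.8\le|W|\le1.2$ it is $O(\eps)$ in $C^2$, and it vanishes unless $0.7\le\sigma\le2.6$.

\emph{Step 3: the solution for small $x$.} Let $I=[\frac12,3]$ and $0.9<|y|<1.1$. For $W$ in the H\"older space $C^{1/2}(I,\R^n)$ with $\|W-y\|\le0.1$, set
\begin{equation}\label{eq:Cauchy}
 w(\sigma)=y+\sigma x+\frac1\pi\int_I\frac{f(W(s),s)}{s-\sigma}\,\dd s .
\end{equation}
We use the Plemelj--Privalov theorem~\cite{Musk}. For a real density $g\in C^{1/2}$ with fixed compact support, the function $\pi^{-1}\int g(s)(s-\sigma)^{-1}\dd s$ is of class $C^{1/2}$ on each closed half-plane, with norm $O(\|g\|)$, and its boundary values have imaginary parts $\pm g$.

It follows that $W\mapsto\re w^+|_I$ is a smooth map with Lipschitz constant $O(\eps)$, whose values lie within $O(\eps+|x|)$ of $y$. For small $\eps$ and $x$ it has a unique fixed point $W$, which depends smoothly on $(x,y)$. Let $w(x,y,\sigma)$ be the corresponding function \eqref{eq:Cauchy}. Then
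\begin{equation}\label{eq:jump}
 w^\pm=W\pm if(W,\sigma)\quad\text{on }I,
\end{equation}
and $w_y=\Id+O(\eps)$ on both closed half-planes. Since $f$ is homogeneous, uniqueness of the fixed point gives $w(x,\lambda y,\lambda\sigma)=\lambda w(x,y,\sigma)$ for $\lambda$ near $1$. We use this relation to define $w$ for all $y\ne0$. The function $w_0-y$ vanishes at infinity, so it is the Cauchy integral of its jump. By uniqueness again, $w(0,y,\sigma)=w_0(y,\sigma)$.

Define the spray $G$ by $w=\sigma x+y-G/\sigma+O(\sigma^{-2})$ at infinity. Differentiation of \eqref{eq:jump} gives
\[
 w_x^\pm=(\Id\pm if_W)W_x,\qquad w_y^\pm=(\Id\pm if_W)W_y .
\]
Hence $w_y^{-1}w_x$ has no jump, and it is entire by Morera's theorem. At infinity it is $\sigma\Id+G_y+O(1/\sigma)$, so it equals $\sigma\Id+G_y$. Thus $w$ solves \eqref{eq:Lax}. By Lemma~\ref{lem:Lax}, $G$ is R-flat and its geodesics are $t\,w(x,y,1/t)$.

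\emph{Step 4: the metric.} If $K=0$, put $F=\psi_0(w(x,y,0))$. By \eqref{eq:w0}, $F(0,y)=\psi_0(\theta y)=\psi(y)$, and the spray of $F$ is $G$.

If $K\ne0$, consider $\Phi_\pm=\sigma\mp c\psi_0(w)$ near $x=0$, $\sigma=\pm c\psi(y)$. These values of $\sigma$ lie off the interval of the jump. By \eqref{eq:w0}, $w$ is there close to the real vector $\theta y$, so $\Phi_\pm$ is defined by the holomorphic extension of $\psi_0$. It vanishes at the given point, and its $\sigma$-derivative there is $1+O(\eps)$. As in Proposition~\ref{prop:constant}, the zeros continue to smooth solutions $Q_\pm$ of \eqref{eq:Funk} with $Q_\pm(0,y)=\pm c\psi(y)$. They are real or complex conjugate. By Lemma~\ref{lem:change}(ii), $F=(Q_+-Q_-)/(2c)$ is a Finsler metric of curvature $K$ near $0$, with $F(0,\cdot)=\psi$.

In both cases $t\,w_0(y,1/t)$ is a geodesic of $F$ with arclength $A_K(t\psi(y))$. By \eqref{eq:w0} and \eqref{eq:hatE}, $E_F=E+O(t^{N+1})$, as required.
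\end{proof}

\section{Complete metrics of negative curvature}\label{sec:complete}

We repeat Hilbert's construction, with the geodesics of an R-flat spray in the place of straight lines.

\begin{proof}[Proof of Theorem~\ref{thmD}]
Apply Lemma~\ref{lem:RH} to $E$, and rescale the result:
\[
 G^\eps(x,y)=\eps G(\eps x,y),\qquad\gamma^\eps(x,y,t)=\eps^{-1}\gamma(\eps x,y,\eps t).
\]
Then $G^\eps$ is R-flat, and $t\delta_k\gamma^\eps=\gamma^\eps_{y^k}$ for its horizontal fields. Let $d$ be the diameter of $\Omega$. For small $\eps$, the map $\gamma^\eps$ is defined for $x\in\Omega$ and $|t||y|\le d+1$. For $|y|=1$ it satisfies
\begin{equation}\label{eq:close}
 \gamma^\eps=x+ty+O(\eps t^2),\quad \gamma^\eps_t=y+O(\eps),\quad
 \gamma^\eps_y=t\Id+O(\eps t^2),\quad\gamma^\eps_{yy}=O(\eps t^2).
\end{equation}
By analyticity in $t$, it solves the geodesic equation on this whole interval.

\emph{Step 1: the exit times.} Choose a smooth function $h$ on $\R^n$ with $\Omega=\{h<0\}$ and $\Hess h\ge m_0\Id$, where $m_0>0$. One may take the square of the gauge of $\Omega$, smoothed near the origin, minus one. For $x\in\Omega$ and $0<|y|\le d+1$, put
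\[
 H_\pm(y)=h\bigl(\gamma^\eps(x,y,\pm1)\bigr).
\]
By homogeneity and \eqref{eq:close}, the map $y\mapsto\gamma^\eps(x,y,\pm1)$ has first derivative $\pm\Id+O(\eps)$ and second derivative $O(\eps)$, uniformly down to $y=0$. Hence $\Hess H_\pm>0$ for all small $\eps$, uniformly in $x$.

In particular, for $|y|=1$ the function $t\mapsto h(\gamma^\eps(x,y,t))$ is strictly convex on $[-d-1,d+1]$. It is negative at $0$ and positive at both ends. It therefore has exactly two zeros $t_-<0<t_+$, and both are simple. The functions $Q_\pm=1/t_\pm$ are smooth and one-homogeneous. They solve \eqref{eq:Funk} by Lemma~\ref{lem:Lax}(iii), applied to $\Phi=h(\gamma^\eps(x,y,1/\sigma))$. Put
\[
 F_\eps=\tfrac12(Q_+-Q_-).
\]

\emph{Step 2: strong convexity.} Let $(q,H)$ be either $(Q_+,H_+)$ or $(-Q_-,H_-)$. Then $q>0$ and $H(y/q(y))=0$. Differentiate this identity twice, at a point where $q(y)=1$, in a direction $v\in\ker\dd q_y$. The result is
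\[
 \dd H_y(y)\,\Hess q_y(v,v)=\Hess H_y(v,v).
\]
Here $\dd H_y(y)>0$, because $r\mapsto H(ry)$ is convex, negative near $0$ and zero at $1$. So $\Hess q_y$ is positive definite on $\R^n/\R y$. The same then holds for the positive function $F_\eps$, which is therefore a Finsler metric (see \cite[Lemma~2.5]{LLZ}). By Lemma~\ref{lem:change}(ii) it has flag curvature $-1$ and spray $G^\eps+Py$. Since $\gamma^\eps(0,y,t)=\eps^{-1}E(\eps t,y)$, this proves (ii). Since $G^\eps(0,y)=-\eps E_2(y)$, Remark~\ref{rem:notflat} gives (iv). Under the hypothesis of (iii), Lemma~\ref{lem:RH}(v) gives $t_\pm(x,-y)=-t_\mp(x,y)$, so $F_\eps$ is reversible.

\emph{Step 3: completeness.} The curve $\gamma^\eps(x,y,t)$, $t_-<t<t_+$, lies in $\Omega$. Since $XQ_\pm=Q_\pm^2$, its $F_\eps$-speed is
\[
 \frac12\Bigl(\frac1{t_+-t}+\frac1{t-t_-}\Bigr).
\]
The integral diverges at both ends. Hence every unit-speed geodesic of $F_\eps$ is defined on $\R$, and $F_\eps$ is forward and backward complete.

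\emph{Step 4: comparison with $F_\Omega$.} Let $|y|=1$ and $g(t)=h(x+ty)$, and let $t^0_-<0<t^0_+$ be the zeros of $g$. Then $F_\Omega=\frac12(1/t_+^0-1/t_-^0)$. For $t\ne0$,
\[
 \Bigl(\frac{g(t)}t\Bigr)'=\frac1{t^2}\Bigl(-g(0)+\int_0^ts\,g''(s)\,\dd s\Bigr)\ge\frac{m_0}2 .
\]
By \eqref{eq:close}, $g(t_\pm)=O(\eps t_\pm^2)$. Therefore $|t_\pm-t^0_\pm|\le(2/m_0)|g(t_\pm)/t_\pm|=O(\eps|t_\pm|)$, uniformly in $x$ and $y$. This proves (i).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BRS} D.~Bao, C.~Robles and Z.~Shen, \emph{Zermelo navigation on Riemannian manifolds}, J. Differential Geom. \textbf{66} (2004), 377--435.
\bibitem{Berwald} L.~Berwald, \emph{\"Uber die $n$-dimensionalen Geometrien konstanter Kr\"ummung, in denen die Geraden die k\"urzesten sind}, Math. Z. \textbf{30} (1929), 449--469.
\bibitem{Bryant} R.~L.~Bryant, \emph{Some remarks on Finsler manifolds with constant flag curvature}, Houston J. Math. \textbf{28} (2002), 221--262.
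\bibitem{CDT} S.~Casey, M.~Dunajski and P.~Tod, \emph{Twistor geometry of a pair of second order ODEs}, Comm. Math. Phys. \textbf{321} (2013), 681--701.
\bibitem{Feng} Y.~Feng, \emph{A normal form for Randers metrics of scalar flag curvature}, arXiv:2611.38315.
\bibitem{Funk} P.~Funk, \emph{\"Uber Geometrien, bei denen die Geraden die K\"urzesten sind}, Math. Ann. \textbf{101} (1929), 226--237.
\bibitem{Grossman} D.~A.~Grossman, \emph{Torsion-free path geometries and integrable second order ODE systems}, Selecta Math. (N.S.) \textbf{6} (2000), 399--442.
\bibitem{LM} C.~Lange and T.~Mettler, \emph{Deformations of the Veronese embedding and Finsler $2$-spheres of constant curvature}, arXiv:1812.00827.
\bibitem{LeM} C.~LeBrun and L.~J.~Mason, \emph{Nonlinear gravitons, null geodesics, and holomorphic disks}, Duke Math. J. \textbf{136} (2007), 205--273.
\bibitem{Li} B.~Li, \emph{On the classification of projectively flat Finsler metrics with constant flag curvature}, Adv. Math. \textbf{257} (2014), 266--284.
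\bibitem{LLZ} B.~Li, K.~Liu and L.~Zhang, \emph{One-fibre determination and maximal domains for projectively flat Finsler metrics}, arXiv:2611.39656.
\bibitem{LZ} B.~Li and W.~Zhao, \emph{Hilbert's fourth problem in the constant curvature setting}, arXiv:2510.25171.
\bibitem{MS} S.~V.~Manakov and P.~M.~Santini, \emph{Inverse scattering problem for vector fields and the Cauchy problem for the heavenly equation}, Phys. Lett. A \textbf{359} (2006), 613--619.
\bibitem{Musk} N.~I.~Muskhelishvili, \emph{Singular Integral Equations}, Noordhoff, Groningen, 1953.
\bibitem{Penrose} R.~Penrose, \emph{Nonlinear gravitons and curved twistor theory}, Gen. Relativity Gravitation \textbf{7} (1976), 31--52.
\bibitem{ShenBook} Z.~Shen, \emph{Differential Geometry of Spray and Finsler Spaces}, Kluwer, Dordrecht, 2001.
\bibitem{Shen} Z.~Shen, \emph{Projectively flat Finsler metrics of constant flag curvature}, Trans. Amer. Math. Soc. \textbf{355} (2003), 1713--1728.
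\bibitem{Shen26} Z.~Shen, \emph{Analytic projective Finsler metrics and sprays}, arXiv:2611.26859.
\bibitem{Troyanov} M.~Troyanov, \emph{Funk and Hilbert geometries from the Finslerian viewpoint}, arXiv:1311.2508.
\end{thebibliography}

\end{document}
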